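\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\Unif}{Unif}

\title{Universality for sandpile groups of random subgraphs}
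\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Keep each edge of an $n$-vertex graph $\Gamma$ independently with probability $q$. When $\Gamma$ is complete, Wood found the limiting distribution of the Sylow $p$-subgroup of the resulting sandpile group. Kang, Lee, and Yu posed the problem of extending her theorem to other graphs $\Gamma$. We prove that the same distribution arises for every connected vertex-transitive graph of degree $d$ as soon as $\min(q,1-q)d\geq C\log n$, with one exception: it fails when $p=2$ and $\Gamma$ is bipartite. For $q\leq 1/2$ the threshold is optimal up to the absolute constant $C$. The result follows from a general criterion, which also covers regular expanders and graphs of minimum degree $0.51n$. In addition, we prove universality for cokernels of partially random symmetric matrices, including symmetric band matrices whose width has the optimal order $\log n$. In particular, symmetric sign matrices of bandwidth $O(\log n)$ can be invertible with high probability.
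\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a graph on $[n]=\{1,\ldots,n\}$ with Laplacian $L$, and let $\Z_0^n$ be the group of integer vectors with sum zero. The \emph{sandpile group} of $\Gamma$ is $S(\Gamma)=\Z_0^n/L\Z^n$. It is finite exactly when $\Gamma$ is connected, and then its order is the number of spanning trees. Write $S(\Gamma)_p=S(\Gamma)\otimes\Z_p$, which is the Sylow $p$-subgroup when $S(\Gamma)$ is finite. The analogue of the Cohen--Lenstra distribution for these groups \cite{CKLPW15} gives a finite abelian $p$-group $B$ the probability
\[
\mu_p(B)=\frac{\#\{\text{symmetric, bilinear, perfect pairings } B\times B\to\mathbb{C}^\times\}}{|B|\,|\Aut(B)|}\prod_{k\geq0}(1-p^{-2k-1}).
\]
Let $\Gamma[q]$ be the random subgraph which keeps each edge of the \emph{host} $\Gamma$ independently with probability $q$.

\begin{theorem}[Wood \cite{Wood17}]\label{thmWood}
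Fix a prime $p$, a real number $0<q<1$, and a finite abelian $p$-group $B$. For the complete graph $K_n$,
\[
\lim_{n\to\infty}\P\big(S(K_n[q])_p\simeq B\big)=\mu_p(B).
\]
\end{theorem}

For the complete host, Theorem \ref{thmWood} has been refined to treat all primes at once \cite{NW25} and to include the canonical pairing \cite{Hodges24}. Jung, Lee, and Yu \cite{JLY26} extended it to $\min(q,1-q)\geq c\log(n)/n$ for any $c>1$. Singhal \cite{S26} proved it for odd $p$ and complete bipartite hosts whose sides have ratio in $(1/p,1]$. M\'esz\'aros \cite{M20} treated random regular graphs. All of these models are invariant under permuting the vertices within one or two large classes.

Kang, Lee, and Yu \cite[Section 1.2]{KLY24} posed the problem of extending Theorem \ref{thmWood} to random graphs in which prescribed edges are forbidden, along with the corresponding problem for symmetric matrices with fixed entries. We solve the first problem for vertex-transitive hosts and for a wide class of other hosts, up to the constant in the threshold (Section \ref{sectgraphs}). The same proof applies to symmetric matrices (Section \ref{sectmatrices}). Our starting point is the idea of robust images, which Rajagopal \cite{R26} introduced for matrices with independent columns.

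Below, $n$ tends to infinity along any infinite set of integers, and $\Gamma,d,\kappa,q,\eps$ may all depend on $n$. We set $C_0=10^5$ and $C=10^7$; neither value is optimized.

\subsection{Random subgraphs of a fixed graph}\label{sectgraphs}
Our first theorem makes no assumption about expansion.

\begin{theorem}\label{thmtransitive}
Let $p$ be a prime. Let $\Gamma$ be a connected vertex-transitive graph on $n$ vertices of degree $d$, and suppose that $\min(q,1-q)\,d\geq C\log n$. If $p$ is odd or $\Gamma$ is not bipartite, then for every finite abelian $p$-group $B$,
\[
\lim_{n\to\infty}\P\big(S(\Gamma[q])_p\simeq B\big)=\mu_p(B).
\]
If $p=2$ and $\Gamma$ is bipartite, then the distribution of $S(\Gamma[q])_2$ does not converge to $\mu_2$.
\end{theorem}

For fixed $q$, this covers every connected Cayley graph whose degree is a large enough multiple of $\log n$, including powers of cycles with diameter of order $n/\log n$. If $q\leq1/2$ and $qd\leq\frac14\log n$, the conclusion fails for every $d$-regular host (Remark \ref{rmksharp}). For complete bipartite hosts, the exception at $p=2$ was found in \cite{FKSW26,S26}.

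Symmetry enters the proof only through the following condition, a coarse version of Chv\'atal's toughness \cite{Chvatal73}.

\begin{definition}\label{defcohesive}
Let $0<\kappa\leq d$. A graph $\Gamma$ on $[n]$ is \emph{$(d,\kappa)$-cohesive} if it has a $d$-regular spanning subgraph and, for every $U\subseteq[n]$, the graph $\Gamma-U$ has at most $1+|U|/\kappa$ components with more than $d/2$ vertices. We call such components \emph{large}. The graph is \emph{$\kappa$-nonbipartite} if $\Gamma-U$ is not bipartite whenever $|U|<\kappa$.
\end{definition}

Taking $U=\emptyset$ shows that cohesive graphs are connected.

\begin{theorem}\label{thmgraphs}
Let $p$ be a prime and let $\Gamma$ be $(d,\kappa)$-cohesive, with $\eps\kappa\geq C_0\log n$. If $p=2$, suppose also that $\Gamma$ is $\kappa$-nonbipartite. Let $\cG$ be a random graph on $[n]$ whose edges appear independently, with probabilities lying in $[\eps,1-\eps]$ for the edges of $\Gamma$ and arbitrary for all other pairs. Then for every finite abelian $p$-group $B$,
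\[
\lim_{n\to\infty}\P\big(S(\cG)_p\simeq B\big)=\mu_p(B).
\]
\end{theorem}

Here are three families to which this applies.

\begin{proposition}\label{propexamples}
Let $\Gamma$ be a connected graph on $n\geq40$ vertices.
\begin{enumerate}[label=(\roman*)]
\item If $\Gamma$ is vertex-transitive of degree $d$, then it is $(d,d/56)$-cohesive, and it is either bipartite or $(d/56)$-nonbipartite.
\item If $\Gamma$ is $d$-regular with second largest adjacency eigenvalue $\lambda_2$, then it is $(d,(d-\lambda_2)/4)$-cohesive.
\item If $\Gamma$ has minimum degree at least $(\frac12+\gamma)n$ with $\gamma>0$, then it is $(2\lfloor n/8\rfloor,\gamma n/5)$-cohesive and $(\gamma n/5)$-nonbipartite.
\end{enumerate}
\end{proposition}

Neither half of the definition of cohesion can be dropped. For even $m$, two copies of $K_m$ glued at a vertex have an $(m-2)$-regular spanning subgraph. But the sandpile group of a random subgraph is a sum of two independent groups, so its $p$-part is trivial with limiting probability $\mu_p(0)^2$. On the other hand, $K_{m,\lceil\alpha m\rceil}$ is highly connected, yet Koplewitz \cite{K23} showed that the $p$-rank grows linearly if $\alpha<1/p$.

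We do not determine the best constant in Theorem \ref{thmtransitive}. For $K_n$ the result of \cite{JLY26} is sharper, and the hypercube, whose degree is $\log_2n$, is not covered.

\subsection{Symmetric matrices with few random entries}\label{sectmatrices}
A random variable $\xi\in\Z_p$ is \emph{$\eps$-balanced} if no residue class mod $p$ has probability greater than $1-\eps$. Wood \cite{Wood17} showed that cokernels of symmetric matrices approach $\mu_p$ if all entries on and above the diagonal are independent and $\eps$-balanced. Sparse and quantitative versions appear in \cite{JLY26,Shen26}. We need only a few of the entries to be balanced.

\begin{theorem}\label{thmmatrices}
Fix a prime $p$ and $0<\eps_0<1$. Let $\Gamma$ be $(d,\kappa)$-cohesive, with $\eps\leq\eps_0$ and $\eps\kappa\geq C_0\log n$. Let $M$ be a random symmetric $n\times n$ matrix over $\Z_p$ with independent entries on and above the diagonal. Suppose that each $M_{vv}$ is $\eps_0$-balanced and that $M_{uv}$ is $\eps$-balanced for each edge $uv$ of $\Gamma$. Then for every finite abelian $p$-group $B$,
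\[
\lim_{n\to\infty}\P(\cok(M)\simeq B)=\mu_p(B).
\]
\end{theorem}

\begin{corollary}\label{corband}
Fix $p$ and $\eps>0$. Let $M$ be a random symmetric $n\times n$ matrix over $\Z_p$ with independent entries on and above the diagonal, such that $M_{ij}$ is $\eps$-balanced whenever $|i-j|\leq C\eps^{-1}\log n$. Then the distribution of $\cok(M)$ converges to $\mu_p$, and $\P(\det M=0)\to0$.
\end{corollary}

\begin{proof}
Put $w=C\eps^{-1}\log n$ and arrange $[n]$ in the cyclic order $1,3,5,\ldots,6,4,2$. Join two indices if their distance in this cycle is at most $\lfloor w/2\rfloor$. The result is a connected vertex-transitive graph of degree at least $w-2$ whose edges lie in the band. Apply Proposition \ref{propexamples}(i) and Theorem \ref{thmmatrices}. The last claim holds because $\mu_p$ is a probability measure on finite groups.
\end{proof}

Kang--Lee--Yu \cite[Section 1.2]{KLY24} asked how many Haar-random entries a symmetric matrix needs for its cokernel to approach $\mu_p$. By Corollary \ref{corband} and Remark \ref{rmksharp}, the order of magnitude is $n\log n$, and it stays the same when the entries are merely $\eps$-balanced.

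The closest earlier results concern matrices without symmetry. M\'esz\'aros \cite{M24} found the exact critical width for Haar-random band matrices. Rajagopal \cite{R26} proved universality for $\eps$-balanced bands of width $\log(n)^{1+\delta}$, and for matrices with $51\%$ of each row and column balanced. Proposition \ref{propexamples}(iii) gives a symmetric counterpart of the latter result. For symmetric band matrices with random signs, Han \cite{Han25} proved invertibility at width $n^\alpha$ with $\alpha>2/3$, with a stretched-exponential failure probability. Corollary \ref{corband} with $p=3$ reaches width $2C\log n$, although it gives no rate.

\subsection{Methods and Outline}
We use Wood's moment method. In \cite{R26}, a map $F:\Z_p^n\to G$ receives a separate \emph{robust image} for each column, computed from the balanced entries of that column. The robust image is \emph{proper} if one of these entries sees a value of $F$ outside it, and each such column saves a factor $1-\eps$. Along a band, the robust image can change only by creating many proper columns, and the savings pay for recording the change.

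This accounting is the basis of our proof, but it meets two obstacles. First, the columns of a symmetric matrix are dependent. In Section \ref{sectmoments} we therefore pass to the Fourier expansion of the Hom-moments used in \cite{JLY26}, which places an element of $G\times\widehat G$ at each vertex. Section \ref{sectfourier} bounds the factors in this expansion, and Section \ref{sectstrat} defines robust images in $G\times\widehat G$. Second, a general host has no intervals, so we cannot list the places where the robust image changes. In Section \ref{sectmain} we bound the entropy of the robust images instead, using a tree on a random set of about $n/d$ vertices. Section \ref{sectexamples} proves Proposition \ref{propexamples}.

Entropy proofs of long-range order go back to Kahn \cite{Kahn01}, and Peled and Spinka \cite{PS20} developed them for general spin systems on $\Z^d$. Those arguments use a bipartition. In its place we expose the vertices in a random order, as in Radhakrishnan's proof of Br\'egman's theorem \cite{Rad97}. The construction of the tree borrows ball growing \cite{GW95} and random sampling \cite{GKR03} from network design.

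\section{The Moment Method}\label{sectmoments}

We treat graphs and matrices together.

\begin{theorem}\label{thmmoments}
Let $G$ be a finite abelian $p$-group. Suppose that either
\begin{enumerate}[label=(\alph*)]
\item $S=S(\cG)_p$, with $\cG$ as in Theorem \ref{thmgraphs}, or
\item $S=\cok(M)$, with $M$ as in Theorem \ref{thmmatrices}.
\end{enumerate}
Then there is a constant $K$, depending only on $G$ and (in case (b)) on $\eps_0$, such that
\[
\Big|\E(\#\Sur(S,G))-|{\wedge^2}G|\Big|\leq Ke^{-\eps\kappa/2000}.
\]
\end{theorem}

The $G$-moment of $\mu_p$ is $|{\wedge^2}G|$ \cite[Theorem 11]{CKLPW15}. By \cite[Theorem 8.3]{Wood17}, if random finitely generated $\Z_p$-modules $S$ satisfy $\E(\#\Sur(S,G))\to|{\wedge^2}G|$ for every finite abelian $p$-group $G$, then $\P(S\simeq B)\to\mu_p(B)$ for every $B$. So Theorem \ref{thmmoments} implies Theorems \ref{thmgraphs} and \ref{thmmatrices}.

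Fix a nontrivial $G$ and let $N=|G|$. View $\Q_p/\Z_p$ inside $\mathbb{R}/\Z$, and write $\e(s)=e^{2\pi is}$ and $\widehat G=\Hom(G,\Q_p/\Z_p)$. On the group $A=G\times\widehat G$ of order $N^2$, define
\[
Q(g,\chi)=\chi(g),\qquad \langle a,b\rangle=Q(a+b)-Q(a)-Q(b).
\]
This pairing is symmetric, bilinear, and perfect. For any symmetric matrix $M$, orthogonality of characters gives
\[
\#\Hom(\cok(M),G)=N^{-n}\sum_{g\in G^n,\ \chi\in\widehat G^n}\e\Big(\sum_{u,v}M_{uv}\chi_v(g_u)\Big).
\]
With $x_v=(g_v,\chi_v)$, the inner sum is $\sum_vM_{vv}Q(x_v)+\sum_{u<v}M_{uv}\langle x_u,x_v\rangle$. If $M$ is the Laplacian of a graph with edge indicators $\xi_{uv}$, this equals $\sum_{u<v}\xi_{uv}Q(x_u-x_v)$.

Accordingly, in case (a) let $M$ be the Laplacian of $\cG$, let $\xi_{uv}$ be its edge indicators, and set $\xi_{vv}=0$ and $t(a,b)=Q(a-b)$. In case (b), set $\xi_{uv}=M_{uv}$ and $t(a,b)=\langle a,b\rangle$. In both cases, independence gives the formula of \cite[Section 2]{JLY26}:
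\begin{equation}\label{eqfourier}
\E(\#\Hom(\cok(M),G))=N^{-n}\sum_{x\in A^n}\Psi(x),\qquad
\Psi(x)=\prod_v\E\,\e(\xi_{vv}Q(x_v))\prod_{u<v}\E\,\e(\xi_{uv}t(x_u,x_v)).
\end{equation}
We call $x\in A^n$ a \emph{configuration}. Put $w_v(a)=|\E\,\e(\xi_{vv}Q(a))|$ and $w_{uv}(a,b)=|\E\,\e(\xi_{uv}t(a,b))|$. These lie in $[0,1]$, so
\begin{equation}\label{eqW}
|\Psi(x)|\leq W(x):=\prod_vw_v(x_v)\prod_{uv\in E(\Gamma)}w_{uv}(x_u,x_v).
\end{equation}

\subsection{Notation and Conventions}
In case (a) we set $\eps_0=1$. Fix a $d$-regular spanning subgraph $\Gamma_0$ of $\Gamma$, and write $\Gamma_0(v)\subseteq\Gamma(v)$ for the neighborhoods of $v$ in the two graphs. The letter $K$ denotes constants depending only on $G$ and $\eps_0$, and $o(1)$ denotes a quantity tending to zero at a rate depending only on $G$ and $\eps_0$. We may always take $n$ large, by increasing $K$. Note that $d\geq\eps d\geq C_0\log n$.

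We write $\|\cdot\|$ for total variation distance and $\Unif(X)$ for the uniform distribution on $X$. Entropy $H$ and mutual information $I$ use natural logarithms. We need two standard inequalities. Pinsker's inequality says that a distribution $\pi$ on $X$ has $H(\pi)\leq\log|X|-2\|\pi-\Unif(X)\|^2$. Gibbs' inequality says that if $Y,Y'$ take finitely many values, and $F\geq0$ is a function determined by $Y'$ with $F(Y)>0$ almost surely, then
\begin{equation}\label{eqgibbs}
H(Y\mid Y')+\E\log F(Y)\leq\E\log\sum_yF(y).
\end{equation}

\section{Bounding the Fourier coefficients}\label{sectfourier}

An edge has weight $1$ in \eqref{eqW} when $t(x_u,x_v)=0$, so we first find the largest pairs of sets between which $t$ vanishes. For $X\subseteq A$, let
\[
X^*=\{a\in A:t(a,b)=0\text{ for all }b\in X\}.
\]
Since $t$ is symmetric, $X\subseteq X^{**}$ and $X^{***}=X^*$.

\begin{definition}
A subgroup $T\leq A$ is \emph{Lagrangian} if $|T|=N$ and $Q$ vanishes on $T$; this implies $T=T^\perp$. In case (b), a \emph{phase} is a Lagrangian subgroup. In case (a), a \emph{phase} is any coset of a subgroup $T$ such that $T=T^\perp$ and $Q$ vanishes on some coset of $T$.
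\end{definition}

Phases are cosets of subgroups of order $N$. Hence two distinct phases share at most $N/2$ elements, and their uniform distributions are at distance at least $1/2$.

\begin{lemma}\label{lemmaphases}
Let $\phi$ be a phase.
\begin{enumerate}[label=(\roman*)]
\item The set $\phi^*$ is a phase, and $\phi^{**}=\phi$.
\item If $b\notin\phi$ and $a$ is uniform on $\phi^*$, then $t(a,b)$ is uniform on a coset of a nontrivial finite subgroup of $\Q_p/\Z_p$.
\item We have $\phi^*=\phi$ if and only if $\phi$ is a coset of a Lagrangian subgroup. This always holds in case (b), and also in case (a) when $p$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (b), all three claims follow from $\phi^*=\phi^\perp=\phi$. In case (a), let $\phi$ be a coset of $T$ and let $Q$ vanish on $c+T$. For $h\in T$ and $y\in A$,
\[
Q(c+y+h)=\langle h,y\rangle+\langle c,y\rangle+Q(y).
\]
As $T=T^\perp$, on each coset of $T$ other than $c+T$ the function $Q$ is equidistributed on a coset of a nontrivial subgroup. Since $Q$ also vanishes on $-c+T$, we get $2c\in T$ and $\phi^*=\phi+c$. This proves (i) and (ii). Finally, $\phi^*=\phi$ means $c\in T$, that is, $T$ is Lagrangian. For odd $p$ this follows from $2c\in T$.
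\end{proof}

The next lemma separates phases from other sets by a gap which does not depend on $G$.

\begin{lemma}\label{lemmagap}
Let $X=X^{**}$. Then $|X||X^*|\leq N^2$. Suppose that $X$ is not a phase. In case (a), $|X||X^*|\leq\frac67N^2$. In case (b), $X$ and $X^*$ are subgroups, and on at least one of them $Q$ is not identically zero.
\end{lemma}

\begin{proof}
In case (b), $X$ is a subgroup and $X^*=X^\perp$, so $|X||X^*|=N^2$. If $Q$ vanishes on both, each is contained in its orthogonal complement. Then both have order $N$, and $X$ is a phase.

In case (a), it suffices to show that $X$ is a phase if $|X||X^*|>\frac67N^2$. Choose $a_0\in X$ and $b_0\in X^*$, and put $c=a_0-b_0$. Let $T$ and $T'$ be the subgroups generated by $X-a_0$ and $b_0-X^*$. For $a\in X$ and $b\in X^*$,
\[
\langle a-a_0,b_0-b\rangle=Q(a-b)-Q(a-b_0)-Q(a_0-b)+Q(a_0-b_0)=0.
\]
Thus $T'\subseteq T^\perp$ and $|T||T'|\leq N^2$, so $|X|>\frac67|T|$ and $|X^*|>\frac67|T'|$.

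The function $f(h)=Q(c+h)$ vanishes on $X-a_0$, and its third differences are zero. Given $h\in T$, choose $h_1,h_2,h_3\in T$ independently and uniformly. With positive probability, $f$ vanishes at all seven points $h+\sum_{i\in J}h_i$ with $\emptyset\neq J\subseteq\{1,2,3\}$, and therefore $f(h)=0$. So $f$ vanishes on $T$, and taking second differences gives $T\subseteq T^\perp$. The same holds for $T'$. Both orders are thus powers of $p$ which are at most $N$, and their product exceeds $N^2/2$. Hence $T=T^\perp=T'$, and $\phi=a_0+T$ is a phase with $\phi^*=b_0+T$. We have $X\subseteq\phi$, while $X^*\subseteq\phi^*$ gives $X=X^{**}\supseteq\phi$.
\end{proof}

We now bound a single Fourier coefficient. Part (i) is the familiar estimate from \cite[Lemma 4.2]{Wood17}. The averaged bounds (ii) and (iii) are independent of $G$, which is why $C_0$ can be absolute.

\begin{lemma}\label{lemmafourier}
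Let $\xi\in\Z_p$ be $\eps$-balanced. There is a function $f:\Q_p/\Z_p\to[0,2]$ such that $|\E\,\e(\xi s)|^2\leq1-\eps f(s)$ for all $s$, and:
\begin{enumerate}[label=(\roman*)]
\item $f(s)\geq N^{-2}$ if $s\neq0$ and $Ns=0$;
\item $f$ has mean $1$ on each coset of a nontrivial finite subgroup;
\item $f\circ Q$ has mean at least $1/4$ on each subgroup $T\leq A$ on which $Q$ is not identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi'$ be an independent copy of $\xi$. The difference $\xi-\xi'$ is a unit with probability at least $\eps$. Let $m$ have its law conditioned on this event, and put $f(s)=\E(1-\cos2\pi ms)$. Then
\[
1-|\E\,\e(\xi s)|^2=\E\big(1-\cos2\pi(\xi-\xi')s\big)\geq\eps f(s).
\]
Part (i) follows from $1-\cos(2\pi/N)\geq N^{-2}$, and (ii) from orthogonality of characters. For (iii), each unit $m$ satisfies
\[
\Big|\frac1{|T|}\sum_{a\in T}\e(mQ(a))\Big|^2=\frac1{|T|}\sum_{h\in T\cap T^\perp}\e(mQ(h)).
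\]
This is at most $1/2$ if $T\not\subseteq T^\perp$. Otherwise $Q$ is a nonzero homomorphism on $T$, and the sum is zero. So the mean in (iii) is at least $1-2^{-1/2}>1/4$.
\end{proof}

\section{Stratification of the configurations}\label{sectstrat}

In this section we separate the main term of \eqref{eqfourier} from the rest, deduce our theorems from a bound on the rest, and define the robust images used to prove that bound.

\begin{definition}
A configuration $x$ is a \emph{ground state} if there are phases $\phi_v\ni x_v$ with $\phi_u=\phi_v^*$ for every edge $uv$ of $\Gamma$. Let $\Omega\subseteq A^n$ be the set of all other configurations, and put
\[
Z=N^{-n}\sum_{x\in\Omega}W(x).
\]
\end{definition}

\begin{proposition}\label{mainprop}
Assume case (a) or case (b) of Theorem \ref{thmmoments}. In case (a) with $p=2$, we also allow $\Gamma$ to be bipartite instead of $\kappa$-nonbipartite. Then $Z\leq Ke^{-\eps\kappa/2000}$.
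\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmmoments} assuming Proposition \ref{mainprop}]
We first count Lagrangian subgroups, as in \cite[Section 3]{JLY26}. Let $T$ be one, and let $G'$ be its projection to $G$. Then $T\cap\widehat G$ annihilates $G'$ and has order $N/|G'|$, so it is the annihilator of $G'$. Hence
\[
T=\{(g,\chi):g\in G',\ \chi|_{G'}=\beta(g,\cdot)\}
\]
for a unique bilinear form $\beta$ on $G'$ with $\beta(g,g)=0$ for all $g$. Every such pair $(G',\beta)$ gives a Lagrangian subgroup. So there are $\ell(G):=\sum_{G'\leq G}|{\wedge^2}G'|$ of them.

The graph $\Gamma$ is connected, and either it is not bipartite or every phase satisfies $\phi^*=\phi$. So the set of ground states is the union of the sets $\phi^n$ with $\phi^*=\phi$. On these sets $t(x_u,x_v)=0$ for all pairs $u,v$, adjacent or not, and in case (b) also $Q(x_v)=0$. Thus $\Psi=1$ on every ground state.

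Each $\phi^n$ has $N^n$ elements, and two of them share at most $(N/2)^n$. By Lemma \ref{lemmaphases}(iii), their number is $N\ell(G)$ in case (a) and $\ell(G)$ in case (b). In case (a) we have $\cok(M)\simeq\Z_p\oplus S$, which accounts for the factor $N$. By \eqref{eqfourier}, \eqref{eqW}, and Proposition \ref{mainprop},
\[
\big|\E(\#\Hom(S,G))-\ell(G)\big|\leq K2^{-n}+Z\leq Ke^{-\eps\kappa/2000}.
\]
Since $\#\Hom(S,G)=\sum_{G'\leq G}\#\Sur(S,G')$, induction on $|G|$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtransitive} assuming Propositions \ref{propexamples} and \ref{mainprop}]
The convergence follows from Theorem \ref{thmgraphs} with $\eps=\min(q,1-q)$ and $\kappa=d/56$.

Now let $p=2$ and let $\Gamma$ be bipartite. Every phase $\phi$ gives $N^n$ ground states, with values in $\phi$ on the first side and in $\phi^*$ on the second. All have $\Psi=1$, because $\xi_{uv}=0$ outside $\Gamma$. As above, $\E(\#\Hom(S,G))$ converges to the number of phases divided by $N$. For $G=\Z/2\Z$, all six cosets of subgroups of order $2$ are phases. So $Y=\#\Hom(S,\Z/2\Z)$ has $\E Y\to3$. Taking $G=(\Z/2\Z)^2$ shows that $\E Y^2$ is bounded. Convergence to $\mu_2$ would therefore force $\E Y\to\ell(\Z/2\Z)=2$, a contradiction.
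\end{proof}

We now adapt the robust images of \cite{R26}. As there, we discard the rare values seen by a vertex and take the closure of what remains. Let $\theta=(\eps d)^{-1/2}$, so that $\theta=o(1)$.

\begin{definition}\label{defrobust}
Let $x$ be a configuration and $v$ a vertex. Let $\pi_v$ be the distribution of $x_u$ for a uniformly random $u\in\Gamma_0(v)$. The \emph{robust image of $x$ at $v$} is
\[
X_v=\{a\in A:\pi_v(a)\geq\theta\}^{**}.
\]
Let $k_v=\#\{u\in\Gamma(v):x_u\notin X_v\}$. The robust image is \emph{proper} if $k_v\geq1$. The vertex $v$ is \emph{ordered} if
\[
X_v\text{ is a phase},\qquad\|\pi_v-\Unif(X_v)\|\leq1/10,\qquad k_v\leq1/\eps.
\]
It is \emph{clean} if it is ordered and $k_v=0$. Let $D$ be the set of vertices which are not ordered. The \emph{defect} of $x$ is
\[
\Delta=\eps_0|D|+\eps\sum_{v\notin D}k_v.
\]
\end{definition}

At most $\Delta/\eps$ vertices fail to be clean.

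\section{Proof of Proposition \ref{mainprop}}\label{sectmain}

\subsection{Overview}
We may assume $Z>0$. For the rest of this section, $x$ is a random element of $\Omega$ chosen with probability proportional to $W(x)$, and $\P$ and $\E$ refer to this choice. Then
\begin{equation}\label{eqlogZ}
\log Z=H(x)+\E\log W(x)-n\log N.
\end{equation}
We attach two labels to each vertex. If $v$ is ordered, let $\sigma_v=\zeta_v=X_v$. Otherwise, let $\sigma_v$ be a fixed extra symbol and let $\zeta_v=\pi_v$. For $R\subseteq[n]$ write $\sigma_R=(\sigma_v)_{v\in R}$, and define
\[
\cI=\min_{R\subseteq[n]}\Big(H(\sigma_R)+\frac1d\sum_uH(\zeta_u\mid\sigma_R)\Big).
\]
This is the cost of recording the robust images. Lemma \ref{lemmaZ} shows that, once this cost is paid, we save a constant multiple of $\E\Delta$. Lemma \ref{lemmainterface} shows that changes in the robust image create defect. Lemma \ref{lemmaI} uses cohesion to bound $\cI$ in terms of these changes, and the cost turns out to be smaller than the saving.

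\subsection{Bounding \texorpdfstring{$Z$}{Z} by the defect}
For a total order $\prec$ on $[n]$ and $a\in A$, put
\[
P_v^\prec(a)=\prod_{i\in\Gamma(v),\ i\prec v}w_{iv}(x_i,a),\qquad P_v(a)=\E_\prec\big(P_v^\prec(a)^2\big),
\]
where $\E_\prec$ averages over a uniformly random order with $x$ fixed. For every order, $W(x)=\prod_vw_v(x_v)P_v^\prec(x_v)$. The second bound below is the saving from a proper robust image.

\begin{lemma}\label{lemmalocal}
Let $\eta=N^4\theta$. For every configuration and every vertex $v$,
\begin{equation}\label{eqoutside}
\sum_{a\notin X_v^*}P_v(a)\leq\eta.
\end{equation}
If $X_v$ is a phase, then also
\begin{equation}\label{eqinside}
\sum_{a\in X_v^*}P_v(a)\leq N\Big(1-\frac{\min(1,\eps k_v)}5\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $a\notin X_v^*$. There is some $b$ with $\pi_v(b)\geq\theta$ and $t(a,b)\neq0$. Let $s\geq\theta d$ be the number of neighbors of $v$ with value $b$. The number of these preceding $v$ is uniform on $\{0,\ldots,s\}$. By Lemma \ref{lemmafourier}(i),
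\[
P_v(a)\leq\frac1{s+1}\sum_{j=0}^s(1-\eps N^{-2})^j\leq\frac{N^2}{\eps\theta d}=N^2\theta.
\]
Summing over $a$ gives \eqref{eqoutside}.

Now let $X_v$ be a phase, and let $f_i$ be the function which Lemma \ref{lemmafourier} attaches to $\xi_{iv}$. Choose $a\in X_v^*$ and $\prec$ uniformly and independently. Let $Y$ be the sum of $f_i(t(x_i,a))$ over those $i\in\Gamma(v)$ with $x_i\notin X_v$ and $i\prec v$. Then $0\leq Y\leq2k_v$, and $Y$ has mean $k_v/2$ by Lemmas \ref{lemmaphases}(ii) and \ref{lemmafourier}(ii). We have $P_v^\prec(a)^2\leq e^{-\eps Y}$. By convexity, the mean of $e^{-\eps Y}$ is at most
\[
1-\tfrac14\big(1-e^{-2\eps k_v}\big)\leq1-\tfrac15\min(1,\eps k_v).\qedhere
\]
\end{proof}

\begin{lemma}\label{lemmaZ}
For large $n$, we have $\log Z\leq\cI-\E\Delta/200+N$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Revealing the label of a neighbor.}
Fix an order $\prec$ and a set $R$ attaining the minimum in the definition of $\cI$. Write $x_{\prec v}=(x_i)_{i\prec v}$. By the chain rule, $H(x)=H(\sigma_R)+\sum_vH(x_v\mid x_{\prec v},\sigma_R)$. For any $u$,
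\[
H(x_v\mid x_{\prec v},\sigma_R)\leq H(x_v\mid x_{\prec v},\zeta_u)+I(x_v;\zeta_u\mid x_{\prec v},\sigma_R).
\]
For fixed $u$, the mutual informations are nonnegative and their sum over all $v$ is $I(x;\zeta_u\mid\sigma_R)=H(\zeta_u\mid\sigma_R)$. Averaging over $u\in\Gamma_0(v)$ and summing over $v$ therefore gives
\begin{equation}\label{eqchain}
H(x)\leq\cI+\frac1d\sum_v\sum_{u\in\Gamma_0(v)}H(x_v\mid x_{\prec v},\zeta_u).
\end{equation}

\textbf{Step 2: Reduction to one vertex.}
We define functions $\lambda_u,\nu_u$ on $A$ which are determined by $\zeta_u$. If $u$ is ordered, let $\lambda_u$ equal $1$ on $X_u$ and $1/n$ elsewhere, and let $\nu_u=\lambda_u/N$. Otherwise, let $\lambda_u=1$ and $\nu_u=\pi_u$. Put
\[
h_u=-\frac1d\sum_{v\in\Gamma_0(u)}\log\big(\nu_u(x_v)\lambda_u(x_v)\big),\qquad
m_u=\max_{i\in[n]}\sum_a\nu_u(a)w_i(a),\qquad
z_{uv}=\sum_a\lambda_u(a)w_v(a)P_v(a).
\]
For $u\in\Gamma_0(v)$, the function $F(a)=\sqrt{\nu_u(a)\lambda_u(a)}\,w_v(a)P_v^\prec(a)$ is determined by $(x_{\prec v},\zeta_u)$, and $F(x_v)>0$ almost surely. By Cauchy--Schwarz,
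\[
\Big(\sum_aF(a)\Big)^2\leq m_u\sum_a\lambda_u(a)w_v(a)P_v^\prec(a)^2.
\]
So \eqref{eqgibbs} gives
\begin{multline*}
H(x_v\mid x_{\prec v},\zeta_u)+\E\log\big(w_v(x_v)P_v^\prec(x_v)\big)\\
\leq\frac12\E\Big(-\log\big(\nu_u(x_v)\lambda_u(x_v)\big)+\log m_u+\log\sum_a\lambda_u(a)w_v(a)P_v^\prec(a)^2\Big).
\end{multline*}
Insert this into \eqref{eqchain} and \eqref{eqlogZ}. Then average over $\prec$, using concavity of the logarithm in the last term. Since $\Gamma_0$ is $d$-regular, we obtain
\begin{equation}\label{eqlocal}
\log Z\leq\cI+\frac12\E\sum_v\ell_v,\qquad
\ell_v:=h_v+\log m_v+\frac1d\sum_{u\in\Gamma_0(v)}\log z_{uv}-2\log N.
\end{equation}

\textbf{Step 3: Ordered vertices.}
Let $v$ be ordered. Then $h_v\leq\log N+2k_v\log(n)/d$ and $m_v\leq1+N/n$. Lemma \ref{lemmalocal} gives
\[
z_{uv}\leq\begin{cases}
N(1-\eps k_v/5)+\eta&\text{if }u\in D,\\
N(1-\eps k_v/5)+N^2/n&\text{if }u\notin D\text{ and }X_u=X_v^*,\\
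N/2+N^2/n+\eta&\text{if }u\notin D\text{ and }X_u\neq X_v^*.
\end{cases}
\]
The last line uses $|X_u\cap X_v^*|\leq N/2$. For large $n$ it is at most $4N/5\leq N(1-\eps k_v/5)$. As $2\log(n)/d\leq\eps/10$, we conclude that
\begin{equation}\label{eqordered}
\ell_v\leq-\frac{\eps k_v}{10}+\frac{2N}n+\frac\eta d\,|\Gamma_0(v)\cap D|.
\end{equation}

\textbf{Step 4: The remaining vertices.}
Let $v\in D$, so that $h_v=H(\pi_v)$ and $m_v\leq1$. The distribution $\pi_v$ has mass at most $N^2\theta=o(1)$ outside $X_v$. Put $\tau=\|\pi_v-\Unif(X_v)\|$. Apply Pinsker's inequality to $\pi_v$ conditioned on $X_v$. Since entropy is uniformly continuous on the distributions on $A$, this gives $h_v\leq\log|X_v|-2\tau^2+o(1)$. By \eqref{eqoutside}, every $z_{uv}$ is at most $y+\eta$, where
\[
y=\sum_{a\in X_v^*}w_v(a)P_v(a)\leq|X_v^*|.
\]
Thus $e^{\ell_v}\leq\beta+o(1)$, where $\beta=N^{-2}|X_v|\,y\,m_v\,e^{-2\tau^2}$. Recall from Lemma \ref{lemmagap} that $|X_v||X_v^*|\leq N^2$. If $\tau>1/10$, then $\beta\leq e^{-1/50}$. If $\tau\leq1/10$, there are three possibilities.
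\begin{itemize}
\item $X_v$ is a phase. Then $k_v>1/\eps$, so $\beta\leq4/5$ by \eqref{eqinside}.
\item $X_v$ is not a phase and we are in case (a). Then $\beta\leq6/7$ by Lemma \ref{lemmagap}.
\item $X_v$ is not a phase and we are in case (b). Lemma \ref{lemmafourier}, applied to $M_{ii}$, gives $w_i\leq1-\frac{\eps_0}2f_i\circ Q$ for a function $f_i$ as in that lemma. If $Q$ is not identically zero on $X_v^*$, then $y\leq(1-\eps_0/8)|X_v^*|$. Otherwise $Q$ is not identically zero on $X_v$. Then each $f_i\circ Q$ has mean at least $\frac14-2\tau\geq\frac1{20}$ under $\pi_v$, so $m_v\leq1-\eps_0/40$. Either way, $\beta\leq1-\eps_0/40$.
\end{itemize}
In every case, $\ell_v\leq-\eps_0/50+o(1)$. Adding these bounds to \eqref{eqordered}, we find for large $n$ that
\[
\sum_v\ell_v\leq-\frac\eps{10}\sum_{v\notin D}k_v-\Big(\frac{\eps_0}{50}-\eta-o(1)\Big)|D|+2N\leq-\frac\Delta{100}+2N.
\]
The lemma now follows from \eqref{eqlocal}.
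\end{proof}

\subsection{Bounding the interface}
Define the \emph{interface} $U=U(x)$ to consist of the vertices which are not clean, together with the clean vertices $v$ having a clean neighbor $u\in\Gamma(v)$ with $X_v\neq X_u^*$. Every edge $uv$ of $\Gamma-U$ then satisfies $X_v=X_u^*$.

Vertices of the second kind contribute nothing to $\Delta$. However, changing a single value makes their robust image proper, and this controls their expected number.

\begin{lemma}\label{lemmainterface}
Every $x\in\Omega$ has $|U|\geq\kappa/2$. Moreover, $\E|U|\leq3\,\E\Delta/\eps$.
\end{lemma}

\begin{proof}
Suppose $|U|<\kappa/2\leq d/2$. Then every vertex has more than $d/2$ neighbors outside $U$. So all components of $\Gamma-U$ are large, and cohesion implies that $\Gamma-U$ is connected.

We claim that $v\mapsto X_v$ extends from $[n]\setminus U$ to an assignment of phases $v\mapsto\psi_v$ on $[n]$ with $\psi_u=\psi_v^*$ on every edge of $\Gamma$. If $\Gamma$ is bipartite, then $X_v$ is some phase $\phi$ on one side and $\phi^*$ on the other, and the claim follows. Otherwise, our hypotheses say that all phases are fixed by $*$ or that $\Gamma-U$ has an odd cycle. Then all the $X_v$ with $v\notin U$ equal one phase $\phi=\phi^*$, and the claim follows again. Each vertex $v$ has a clean neighbor $u\notin U$, so $x_v\in X_u=\psi_v^*$. Hence $x$ is a ground state. This proves the first statement.

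Now fix $v$, and let $\Omega_v$ be the set of $x\in\Omega$ for which $v$ is clean and lies in $U$. For each $x\in\Omega_v$, write $\phi=X_v$ and choose one clean neighbor $u$ with $X_u^*\neq\phi$. For each of the at least $N/2$ elements $b\in X_u^*\setminus\phi$, form $x'$ by replacing $x_u$ with $b$. All neighbors of $u$ have values in $X_u$, so every edge at $u$ has weight $1$ in $x'$. Also $w_u(b)=1$, in case (b) because $X_u^*$ is Lagrangian. Thus $W(x')\geq W(x)$.

In $x'$, the distribution $\pi_v$ is within $1/10+1/d<1/4$ of $\Unif(\phi)$. This has two consequences. First, a phase containing all values of $x'$ on $\Gamma(v)$ would share more than $3N/4$ elements with $\phi$. It would then equal $\phi$, which does not contain $b$. So no such phase exists, which means that $x'\in\Omega$ and $v$ is not clean in $x'$. Second, $x'$ determines $\phi$, and then it determines $u$ as the only neighbor of $v$ with value outside $\phi$. Since $x_u\in\phi$, each $x'$ arises from at most $N$ pairs $(x,b)$. Therefore
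\[
\frac N2\,\P(x\in\Omega_v)\leq N\,\P(v\text{ is not clean}).
\]
So $\P(v\in U)\leq3\,\P(v\text{ is not clean})$, and we sum over $v$.
\end{proof}

\subsection{Bounding \texorpdfstring{$\cI$}{I}}
We begin with a deterministic lemma about cohesive graphs. Given vertex weights $\delta:[n]\to[0,\infty)$, let $\rho(u,v)$ be the least total weight of the vertices of a path from $u$ to $v$ in $\Gamma$, endpoints included. In particular, $\rho(v,v)=\delta(v)$. Put
\[
s(v)=\delta(v)+\frac2d\sum_{u\in\Gamma_0(v)}\delta(u).
\]

\begin{lemma}\label{lemmatree}
For every nonempty $R\subseteq[n]$, the complete graph on $R$ has a spanning tree $\mathcal T$ with
\[
\sum_{uv\in E(\mathcal T)}\rho(u,v)\leq2\sum_{v\in R}s(v)+\frac2\kappa\sum_{v\in[n]}\delta(v).
\]
\end{lemma}

\begin{proof}
Let $\rho(v)=\min_{y\in R}\rho(y,v)$. Choose a minimizer $y(v)$, with $y(v)=v$ for $v\in R$. For $r\geq0$, define
\[
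V_r=\{v:\rho(v)\leq r\},\qquad U_r=\{v:\rho(v)-\delta(v)\leq r<\rho(v)\}.
\]
Every neighbor of a vertex of $V_r$ lies in $V_r\cup U_r$. Hence each component of the subgraph induced on $V_r$ is a component of $\Gamma-U_r$. Also, $\int_0^\infty|U_r|\,dr=\sum_v\delta(v)$.

Let $J_r$ be the graph on $R$ joining $y$ to $y'$ when $\rho(y,y')\leq2r$, and let $c(r)$ be its number of components. If $v,v'\in V_r$ are adjacent, then $\rho(y(v),y(v'))\leq2r$. So two elements of $R$ in the same component of $V_r$ are in the same component of $J_r$.

Suppose that $y\in R$ and $s(y)\leq r$. By Markov's inequality, at least $d/2$ vertices $u\in\Gamma_0(y)$ satisfy $\delta(y)+\delta(u)\leq s(y)$. These vertices and $y$ lie in $V_r$, so $y$ lies in a large component of $V_r$. Cohesion now gives
\[
c(r)\leq\#\{y\in R:s(y)>r\}+1+|U_r|/\kappa.
\]
By Kruskal's algorithm, a minimum spanning tree for $\rho$ has exactly $c(r)-1$ edges longer than $2r$. Its length is therefore $2\int_0^\infty(c(r)-1)\,dr$, and the lemma follows.
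\end{proof}

\begin{lemma}\label{lemmaI}
For large $n$, we have $\displaystyle\cI\leq K+\frac{32\log n}\kappa\,\E|U|+o(1)\,\E\Delta$.
\end{lemma}

\begin{proof}
Take $\delta(v)=\P(v\in U)$, so that $\sum_v\delta(v)=\E|U|$. Given $u,v$, fix a path attaining $\rho(u,v)$. It meets $U$ with probability at most $\rho(u,v)$. When it avoids $U$, the label $\sigma_v$ equals $\sigma_u$ or $\sigma_u^*$, according to the parity of the path. Apply \eqref{eqgibbs} with $F$ equal to $1$ at this predicted value and $n^{-2}$ at all other values, making an arbitrary prediction if $\sigma_u$ is the extra symbol. For large $n$ there are at most $n$ possible labels, so
\[
H(\sigma_v\mid\sigma_u)\leq2\rho(u,v)\log n+1/n.
\]
The chain rule along the tree from Lemma \ref{lemmatree} gives, for every $R$,
\[
H(\sigma_R)\leq K+4\log n\Big(\sum_{v\in R}s(v)+\frac{\E|U|}\kappa\Big).
\]
Now choose $R$ by including each vertex independently with probability $1/d$, and write $\E_R$ for the average over this choice. Since $\sum_vs(v)=3\,\E|U|$ and $\kappa\leq d$,
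\begin{equation}\label{eqsample}
\E_RH(\sigma_R)\leq K+\frac{16\log n}\kappa\,\E|U|.
\end{equation}
The event $u\in R$ is independent of $R\cap[u-1]$, so the chain rule also gives
\begin{equation}\label{eqsubmodular}
\E_RH(\sigma_R)=\frac1d\sum_u\E_RH(\sigma_u\mid\sigma_{R\cap[u-1]})\geq\frac1d\sum_u\E_RH(\sigma_u\mid\sigma_R).
\end{equation}
Finally, $\sigma_u$ determines $\zeta_u$ unless $u\in D$, and $\pi_u$ has at most $(d+1)^{N^2}$ possible values. Hence
\[
H(\zeta_u\mid\sigma_R)\leq H(\sigma_u\mid\sigma_R)+N^2\log(d+1)\,\P(u\in D).
\]
Together with \eqref{eqsubmodular}, this shows that
\[
\cI\leq2\,\E_RH(\sigma_R)+\frac{N^2\log(d+1)}d\,\E|D|.
\]
Now use \eqref{eqsample}, the bound $|D|\leq\Delta/\eps_0$, and $d\geq C_0\log n$.
\end{proof}

\subsection{Combining the bounds}

\begin{proof}[Proof of Proposition \ref{mainprop}]
By Lemmas \ref{lemmaZ}, \ref{lemmainterface}, and \ref{lemmaI},
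\[
\log Z\leq K+\Big(\frac{96\log n}{\eps\kappa}+o(1)-\frac1{200}\Big)\E\Delta.
\]
Since $\eps\kappa\geq10^5\log n$, the coefficient of $\E\Delta$ is at most $-1/300$ for large $n$. The two statements of Lemma \ref{lemmainterface} give $\E\Delta\geq\eps\kappa/6$. Thus $\log Z\leq K-\eps\kappa/1800$.
\end{proof}

\section{Proof of Proposition \ref{propexamples}}\label{sectexamples}

For a vertex-transitive graph, we build a small connected subgraph which is likely to meet each large component, and we move it by a random automorphism. The other two families are handled directly.

\begin{proof}[Proof of Proposition \ref{propexamples}]
Fix $U\subseteq[n]$, and let $V_1,\ldots,V_b$ be the large components of $\Gamma-U$. In proving cohesion we may assume $b\geq2$.

(i) Note that $d\geq2$. Start with a set $Y$ consisting of one vertex. While some vertex is at distance at least $3$ from $Y$, add to $Y$ a vertex at distance exactly $3$, and record a path of length $3$ joining it to the previous set. The closed neighborhoods of the vertices of $Y$ are disjoint, so $|Y|\leq n/d$. We obtain a connected subgraph with at most $3n/d$ edges which is within distance $2$ of every vertex.

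Let $R$ contain each vertex independently with probability $2/d$, and attach each vertex of $R$ to this subgraph by a path of length at most $2$. This gives a connected subgraph $\mathcal T$ containing $R$, with $\E|E(\mathcal T)|\leq7n/d$. Let $g$ be an independent uniformly random automorphism of $\Gamma$. Then $gR$ has the same distribution as $R$, so it meets the sets $V_i$ independently, each with probability at least $1-e^{-1}>1/2$.

Let $m$ be the number of edges of $g\mathcal T$ with an endpoint in $U$. Deleting these edges splits $g\mathcal T$ into at most $m+1$ components, none of which meets two of the $V_i$. So if $gR$ meets $V_1$, then $m$ is at least the number of $i\geq2$ for which $gR$ meets $V_i$. By transitivity,
\[
\frac{b-1}4\leq\E m\leq\frac{2|U|}n\cdot\frac{7n}d.
\]
Thus $b\leq1+56|U|/d$.

Suppose that $\Gamma$ is not bipartite, and take a shortest odd cycle, of length $k$. If $k\geq5$, a vertex with three neighbors on the cycle would produce a shorter odd cycle. So in all cases each vertex has at most three neighbors on it, and $kd\leq3n$. If $|U|<d/3$, the image of the cycle under $g$ contains $k|U|/n<1$ vertices of $U$ on average. Some image therefore avoids $U$, and $\Gamma-U$ is not bipartite.

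(ii) Put $\kappa=(d-\lambda_2)/4$. At least $b-1$ of the $V_i$ have at most $n/2$ vertices. By the variational characterization of $\lambda_2$, the number of edges leaving each of them is at least $(d-\lambda_2)|V_i|(1-|V_i|/n)\geq\kappa d$. All these edges end in $U$, so $(b-1)\kappa d\leq d|U|$.

(iii) Katerinis \cite{Kat85} proved that a graph of minimum degree at least $\max(n/2,d)$ has a $d$-regular spanning subgraph whenever $dn$ is even and $n\geq4d-5$. This applies to $d=2\lfloor n/8\rfloor\geq n/5$. If $|U|<2\gamma n$, then every vertex of $\Gamma-U$ has more than $(n-|U|)/2$ neighbors in $\Gamma-U$, so this graph is connected and not bipartite. If $|U|\geq2\gamma n$, then $b\leq2n/d\leq10\leq|U|/(\gamma n/5)$.
\end{proof}

\begin{remark}\label{rmksharp}
The logarithmic thresholds in Theorem \ref{thmtransitive} and Corollary \ref{corband} have the correct order.

Let $\Gamma$ be $d$-regular, with $q\leq1/2$ and $qd\leq\frac14\log n$. The number of isolated vertices of $\Gamma[q]$ has mean $m=n(1-q)^d\geq\sqrt n$ and variance at most $m+2qdm^2/n=o(m^2)$. So $S(\Gamma[q])_p$ is infinite with probability tending to $1$.

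Next, let $M$ be symmetric with at most $\frac14n\log_pn$ Haar-random entries, independent up to symmetry, and with all other entries zero. At least half of the rows contain at most $\frac12\log_pn$ random entries. Among these we can greedily choose at least $n/(2+\log_pn)$ rows which share no random variable. They vanish mod $p$ independently, each with probability at least $n^{-1/2}$. So the $p$-rank of $\cok(M)$ tends to infinity in probability.
\end{remark}

\end{document}
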